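\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\Es}{E^s}
\newcommand{\Ec}{E^c}
\newcommand{\Eu}{E^u}
\newcommand{\Ecs}{E^{cs}}
\newcommand{\Ecu}{E^{cu}}
\newcommand{\sans}{\setminus}
\newcommand{\ti}{\times}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\epsilon}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{\textbf{Remark}}

\title{Anomalous systems with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct partially hyperbolic diffeomorphisms with one-dimensional center
which fall outside the classification known in dimension three. One family is
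defined on the 4-manifolds $\Sigma\ti\bbT^2$, with $\Sigma$ a surface of any genus
at least two, and has no closed center curves. The other is dynamically coherent
and is defined on products of spheres with solvmanifolds.
\end{abstract}

\maketitle

\section{Introduction}

In dimension three, the center bundle of a partially hyperbolic diffeomorphism is
a line, and the classification of these systems rests on two kinds of models:
algebraic maps and Anosov flows. It is natural to ask whether the same models
account for all systems with one-dimensional center, whatever the dimension of
the manifold. In this paper, we show that they do not, and that new systems
already appear in dimension four.

The theory for a closed 3-manifold $M$ has three main parts.
\begin{enumerate}
\item[(a)] If there is a torus tangent to the center-stable or center-unstable
bundle, then $M$ is finitely covered by a torus bundle over the circle
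\cite{RHRHU11}. Hammerlindl and Potrie classified the dynamics in this case
\cite{HP19}.
\item[(b)] The manifold is aspherical \cite{BI08,Par10}. If $\pi_1(M)$ is
virtually solvable and there is no torus as in (a), then a finite lift of an
iterate is leaf conjugate to an algebraic map \cite{HP15}. The second hypothesis
holds for every absolutely partially hyperbolic system.
\item[(c)] If $\pi_1(M)$ is not virtually solvable, then every chain transitive
system is a collapsed Anosov flow. This is due to Fenley and Potrie \cite{FP25},
who also announce joint work with Hammerlindl removing the transitivity
assumption.
\end{enumerate}
A collapsed Anosov flow comes with a map sending the orbits of an Anosov flow to
curves tangent to the center \cite{BFP23}. In particular, it has closed center
curves. We show that (a) and the general form of (c) fail in dimension four, and
that (b) fails in dimension five and above.

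\medskip

We first fix the terminology. A diffeomorphism $f$ of a closed manifold $M$ is
\emph{partially hyperbolic} if $TM=\Es\oplus\Ec\oplus\Eu$ for continuous, non-zero,
$Df$-invariant subbundles, and there is $k\ge1$ such that
\[
 \|Df^kv^s\|<\|Df^kv^c\|<\|Df^kv^u\|
 \quad\text{and}\quad
 \|Df^kv^s\|<1<\|Df^kv^u\|
\]
whenever $v^s,v^c,v^u$ are unit vectors in the three bundles over a common point.
One may take $k=1$ after a change of metric \cite{Gou07}. The map is
\emph{absolutely} partially hyperbolic if the three vectors are allowed to lie
over different points. Write $\Ecs=\Es\oplus\Ec$ and $\Ecu=\Ec\oplus\Eu$. A
\emph{$cs$-torus} or \emph{$cu$-torus} is an embedded torus tangent to $\Ecs$ or
$\Ecu$, and a \emph{center curve} is a $C^1$ immersed curve tangent to $\Ec$.

\begin{thm}\label{thm:four}
Let $\varphi$ be a pseudo-Anosov homeomorphism of a closed oriented surface
$\Sigma$ of genus at least two, with an even number of prongs at each singularity.
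Let $A$ be a hyperbolic automorphism of $\bbT^2$ whose spectral radius is larger
than the dilatation of $\varphi$. Then an iterate of $\varphi\ti A$ is isotopic to
a $C^\infty$ diffeomorphism $f$ of $\Sigma\ti\bbT^2$ such that
\begin{enumerate}
\item $f$ is partially hyperbolic with $\dim\Es=2$ and $\dim\Ec=\dim\Eu=1$,
\item for each singularity $p$, the fiber $\{p\}\ti\bbT^2$ is an attracting
$cu$-torus,
\item there is no closed center curve, and
\item there is no foliation tangent to $\Ec$.
\end{enumerate}
\end{thm}

Such maps $\varphi$ exist in every genus $\ell\ge2$. For instance, take a double
cover of $\bbT^2$ branched over $2\ell-2$ periodic points of a linear Anosov map,
and lift an iterate of that map. The fundamental group of $\Sigma\ti\bbT^2$ is not
virtually solvable, so item (2) is in contrast with (a). By item (3), no finite
lift of an iterate of $f$ is a collapsed Anosov flow or a skew product with center
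circles.

The second family has neither the incoherence nor the low regularity of the first.
Its members have solvable fundamental group.

\begin{thm}\label{thm:sphere}
For each $n\ge1$, there are a torus bundle $F$ over the circle, of dimension
$3n+1$, and a real analytic diffeomorphism $f$ of $S^n\ti F$ such that
\begin{enumerate}
\item $f$ is absolutely partially hyperbolic, $\dim\Ec=1$, and $Df$ is an isometry
on $\Ec$,
\item each of $\Es$, $\Ec$, $\Eu$, $\Ecs$, and $\Ecu$ is tangent to an invariant
real analytic foliation,
\item the center leaves are the orbits of a flow commuting with $f$, and for both
$f$ and this flow, the copies of $F$ over the two poles of $S^n$ form an
attractor-repeller pair, and
\item in no finite cover is the center foliation homeomorphic to the orbit
foliation of a volume preserving flow.
\end{enumerate}
\end{thm}

The center foliation of an algebraic model is, in a finite cover, the orbit
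foliation of a volume preserving flow. Hence item (4) rules out a leaf conjugacy
to such a model, already on the five-dimensional solvmanifold $S^1\ti F$. For
$n\ge2$, the manifold has polycyclic fundamental group and is not aspherical.

Several constructions of partially hyperbolic systems on new manifolds are known
\cite{GORH15,Gog18}, but their center bundles have higher dimension. The closest
to Theorem \ref{thm:four} is due to Hammerlindl \cite{Ham16}, who produces $cs$
and $cu$-tori in skew products on $N\ti\bbT^D$ for an arbitrary base $N$. There,
the center has the dimension of $N$. Ures and Yu \cite{UY26} study compact
center-unstable submanifolds for systems on tori with one-dimensional center. The
exotic four-dimensional examples of Fenley, Mann, and Potrie \cite{FMP26} are
Anosov flows. As far as we know, every earlier example with one-dimensional center
is derived from an algebraic map or an Anosov flow, possibly after taking an
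extension with Anosov fibers.

The examples here are not transitive, and we do not prove a classification in
dimension four. In particular, we leave open whether the two kinds of models
suffice for transitive systems. For the type of skew product used in
Theorem \ref{thm:four}, the attracting or repelling tori cannot be avoided. See
Proposition \ref{prop:forced}.

\medskip

The proof of Theorem \ref{thm:four} starts by opening each singularity of
$\varphi$ into a sink. This is the classical DA construction \cite{Sma67,BL98}.
Away from the sinks, the center bundle is the unstable line field of $\varphi$.
The obstacle is that this line field has non-zero index at each sink and so does
not extend. We remove the obstacle by tilting the line out of the surface until,
over the sink, it becomes the stable direction of $A$. Exchanging a base direction
for a fiber direction is the idea behind the incoherent example of Rodriguez
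Hertz, Rodriguez Hertz, and Ures \cite{RHRHU16}, and it was developed further in
\cite{Ham16}. The new point is that, in codimension two, this exchange can absorb a
prong singularity.

For Theorem \ref{thm:sphere}, we use a solvmanifold $F$ foliated by hyperbolic
spaces, in the manner of Inoue \cite{Ino74}. The geodesic flow along such a
foliation is hyperbolic inside the leaves \cite{BGM20}, but here it is not
hyperbolic across them. We compose it with an automorphism of $F$ which is an
isometry between leaves and is hyperbolic in the transverse direction.

Section \ref{sec:base} constructs the map on $\Sigma$, and section
\ref{sec:switch} constructs $f$ and its splitting. Section \ref{sec:curves}
studies the center curves and completes the proof of Theorem \ref{thm:four}.
Section \ref{sec:leaves}, which is independent of the others, proves Theorem
\ref{thm:sphere}. Two standard lemmas on cocycles are proved in an appendix.

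\section{Dynamics on the base}\label{sec:base}

Let $\varphi$ and $A$ be as in Theorem \ref{thm:four}, and let $P\subset\Sigma$ be
the set of singularities. It is finite and non-empty. After replacing both maps by
the same iterate, assume that $\varphi$ fixes every point of $P$ and every prong,
and that $A$ has positive eigenvalues $\lam^{-1}<1<\lam$. If $\mu$ is the
dilatation of $\varphi$, then $1<\mu<\lam$. Fix constants $\alpha$, $N$, and
$\ep>0$ with
\[
 \mu^\alpha=\lam,\qquad N>\alpha,\qquad \mu(1+\ep)<\lam .
\]
Note that $\alpha>1$.

We use the flat structure of $\varphi$; see \cite{FLP79}. The surface
$\Sigma\sans P$ has charts with transition maps
$(x,y)\mapsto\pm(x,y)+\text{const}$, and in these charts
$D\varphi=\pm\operatorname{diag}(\mu,\mu^{-1})$. Let $X$ be the horizontal line
field on $\Sigma\sans P$.

\begin{lemma}\label{lemma:noconn}
No horizontal leaf is closed, and no horizontal segment joins two points of $P$,
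equal or not.
\end{lemma}
\begin{proof}
The flat lengths of closed geodesics and of saddle connections are bounded away
from zero, and $\varphi^{-1}$ divides horizontal lengths by $\mu$.
\end{proof}

A singularity $p$ with $2m$ prongs is a cone point of angle $2\pi m$, where
$m\ge2$. Take polar coordinates $(r,\theta)$ at $p$, with
$\theta\in\bbR/2\pi m\bbZ$ and with the horizontal prongs at $\theta\in\pi\bbZ$.
The functions
\[
 x=r\cos\theta\quad\text{and}\quad y=r\sin\theta
\]
are single valued near $p$. This is the only use of the assumption that the number
of prongs is even. They give flat coordinates on each of the $4m$ quadrants at
$p$. The map $\varphi$ preserves each quadrant and has the form $(\mu x,y/\mu)$
there. Choose $r_0>0$ so that the discs of radius $2\mu r_0$ about the points of
$P$ are embedded and pairwise disjoint.

Give $\Sigma$ the smooth structure defined by the flat charts away from $P$ and by
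the chart
\[
 \zeta=r^Ne^{i\theta/m}
\]
at each point of $P$. Any two smooth structures on a surface differ by a
homeomorphism isotopic to the identity, so we are free to make this choice.

\begin{prop}\label{prop:base}
There are a $C^\infty$ diffeomorphism $g$ of $\Sigma$, isotopic to $\varphi$, and a
compact invariant set $\Lambda\subset\Sigma\sans P$ with the following properties.
\begin{enumerate}
\item Near each point of $P$, $g(r,\theta)=(r/\mu,\theta)$. That is,
$g(\zeta)=\mu^{-N}\zeta$.
\item On $\Sigma\sans P$, the derivative $Dg$ preserves $X$ and multiplies the flat
norm on $T\Sigma/X$ by $\mu^{-1}$.
\item On $\Lambda$, it multiplies the flat norm on $X$ by a factor lying in
$[1,\mu(1+\ep)]$.
\item The non-wandering set of $g$ is contained in $\Lambda\cup P$.
\end{enumerate}
\end{prop}
\begin{proof}
As $\int dr/r$ diverges at zero, there is a smooth non-decreasing function
$\psi:[0,\infty)\to[\mu^{-2},1]$ which equals $\mu^{-2}$ near zero, equals $1$ on
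$[r_0/2,\infty)$, and satisfies $r\psi'(r)\le\ep$. Define $h$ to be the identity
outside the discs $\{r<r_0\}$. Inside such a disc, let $h$ preserve each quadrant
and set $h(x,y)=(\psi(r)x,y)$. Since
$\partial_x(\psi(r)x)=\psi(r)+\psi'(r)x^2/r$,
\begin{equation}\label{eq:stretch}
 \psi(r)\le\partial_x\bigl(\psi(r)x\bigr)\le1+\ep .
\end{equation}
Thus $h$ is increasing on horizontal segments. It is a homeomorphism of $\Sigma$
and a diffeomorphism of $\Sigma\sans P$. It is supported in disjoint discs, and so
is isotopic to the identity.

Set $g=\varphi\circ h$. On each disc,
\[
 g(x,y)=\bigl(\mu\psi(r)x,\ y/\mu\bigr).
\]
This gives items (1) and (2), and item (1) shows that $g$ is also a smooth
diffeomorphism near $P$.

Each point of $P$ is a sink. Let $\Lambda$ be the complement of the union of their
basins. Then $\Lambda$ is compact and invariant, and item (4) holds. Let $r_1$ be
the least solution of $\mu\psi(r)=1$. At a point with $r<r_1$, the map $g$
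multiplies $r$ by at most $\mu\psi(r)<1$. Since $\psi$ is non-decreasing, the orbit
of such a point converges to the sink. Hence a point of $\Lambda$ either lies
outside the discs, where $X$ is stretched by $\mu$, or satisfies $\mu\psi(r)\ge1$.
In the latter case, item (3) follows from \eqref{eq:stretch}.
\end{proof}

\section{Switching the center}\label{sec:switch}

Let $e_-$ and $e_+$ be eigenvectors of $A$ for $\lam^{-1}$ and $\lam$. Equip
$M=\Sigma\ti\bbT^2$ with the product of a smooth metric on $\Sigma$ and the flat
metric in which $e_-,e_+$ are orthonormal.

Choose a smooth function $\chi(r)$ which equals $1$ near zero and vanishes for
$r\ge r_0/2$. Define $u:\Sigma\to\bbR$ by
\[
 u=\chi(r)\,r^\alpha\cos\theta
\]
on the discs $\{r<r_0\}$ and by $u=0$ elsewhere. This function is continuous on
$\Sigma$ and smooth on $\Sigma\sans P$. Therefore
\[
 \Phi(z,v)=(z,\ v+u(z)e_-)
\]
is a homeomorphism of $M$ and a diffeomorphism of $(\Sigma\sans P)\ti\bbT^2$.
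Define
\[
 f=\Phi\circ(g\ti A)\circ\Phi^{-1}.
\]

\begin{lemma}\label{lemma:smooth}
The map $f$ is a $C^\infty$ diffeomorphism isotopic to $\varphi\ti A$, and it
agrees with $g\ti A$ near $P\ti\bbT^2$.
\end{lemma}
\begin{proof}
Direct computation gives
\[
 f(z,v)=\bigl(g(z),\ Av+w(z)e_-\bigr)
 \quad\text{where}\quad
 w=u\circ g-\lam^{-1}u .
\]
The function $w$ is smooth on $\Sigma\sans P$. Near $P$, item (1) of Proposition
\ref{prop:base} gives $u\circ g=\mu^{-\alpha}u=\lam^{-1}u$, so $w$ vanishes there.
Scaling $w$ to zero gives an isotopy from $f$ to $g\ti A$.
\end{proof}

The formula for $f$ shows that the bundles
\[
 \Eu=\bbR e_+\quad\text{and}\quad\Ecs=T\Sigma\oplus\bbR e_-
\]
are invariant and that $Df$ stretches $\Eu$ by exactly $\lam$. Define a line field
$\Ec\subset\Ecs$ by
\[
 \Ec=\begin{cases}
 D\Phi(X\oplus0)&\text{on }(\Sigma\sans P)\ti\bbT^2,\\
 \bbR e_-&\text{on }P\ti\bbT^2.
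 \end{cases}
\]

\begin{prop}\label{prop:cont}
The line field $\Ec$ is invariant and continuous on all of $M$.
\end{prop}
\begin{proof}
Invariance follows from item (2) of Proposition \ref{prop:base} and from Lemma
\ref{lemma:smooth}. Continuity only needs to be checked along $P\ti\bbT^2$. Over a
small punctured disc about $p\in P$, the line $\Ec$ is spanned by
$\partial_x+(\partial_xu)e_-$, where $u=xr^{\alpha-1}$. We have
\[
 \partial_xu=r^{\alpha-1}\bigl(1+(\alpha-1)\cos^2\theta\bigr)\ge r^{\alpha-1}.
\]
On the other hand, $|dr(\partial_x)|\le1$ and $|d\theta(\partial_x)|\le1/r$, so in
the smooth chart at $p$,
\[
 |d\zeta(\partial_x)|\le(N+1)\,r^{N-1}.
\]
The ratio of the base component to the fiber component is then at most
$(N+1)r^{N-\alpha}$. As $N>\alpha$, the line $\Ec$ converges to $\bbR e_-$ as
$r\to0$, uniformly in the other coordinates.
\end{proof}

It follows that $Q=\Ecs/\Ec$ is a continuous bundle of rank two on which $Df$ acts.
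Write $\|Df^k|_Q\|$ for the pointwise norm of this action.

\begin{prop}\label{prop:rates}
As $k\to\infty$, each of
\[
 \|Df^k|_Q\|,\qquad
 \frac{\|Df^k|_Q\|}{\|Df^k|_{\Ec}\|},\qquad\text{and}\qquad
 \frac{\|Df^k|_{\Ec}\|}{\lam^k}
\]
tends to zero uniformly on $M$.
\end{prop}
\begin{proof}
Since $\Ec$ is one-dimensional, the logarithms of these three sequences are
subadditive. The map $f$ covers $g$, so its non-wandering set lies in
$(\Lambda\cup P)\ti\bbT^2$. By Lemma \ref{lemma:subadd} in the appendix, it is
enough to prove uniform convergence on that set. Below, $C$ denotes a constant
independent of $k$.

On $P\ti\bbT^2$, the bundle $Q$ is identified with $T\Sigma$, and
\[
 \|Df^k|_{\Ec}\|=\lam^{-k}
 \quad\text{and}\quad
 \|Df^k|_Q\|\le C\mu^{-Nk}.
\]
The three limits hold since $\mu^{-N}<\mu^{-\alpha}=\lam^{-1}<1$.

The map $\Phi$ is a diffeomorphism near the compact invariant set
$\Lambda\ti\bbT^2$. There, its derivative identifies $\Ec$ with $X$, and $Q$ with
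$(T\Sigma/X)\oplus\bbR e_-$. The map $g\ti A$ contracts these last two summands by
$\mu^{-1}$ and $\lam^{-1}$. Proposition \ref{prop:base} then gives
\[
 C^{-1}\le\|Df^k|_{\Ec}\|\le C\mu^k(1+\ep)^k
 \quad\text{and}\quad
 \|Df^k|_Q\|\le C\mu^{-k}.
\]
The three limits hold since $1<\mu$ and $\mu(1+\ep)<\lam$.
\end{proof}

\begin{proof}[Proof of items (1) and (2) of Theorem \ref{thm:four}]
By Proposition \ref{prop:rates} and Lemma \ref{lemma:complement}, the line $\Ec$
has a continuous invariant complement $\Es$ in $\Ecs$. The projection $\Es\to Q$
is an isomorphism of bundles over a compact space and commutes with $Df$. Hence
Proposition \ref{prop:rates} remains true with $\Es$ in place of $Q$, and for
large $k$,
\[
 \|Df^k|_{\Es}\|<1
 \quad\text{and}\quad
 \|Df^k|_{\Es}\|<\|Df^k|_{\Ec}\|<\lam^k=\|Df^k|_{\Eu}\|
\]
at every point. This is item (1). Over $p\in P$, we have
$\Ecu=\bbR e_-\oplus\bbR e_+$, so the fiber is a $cu$-torus. It is attracting
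because $p$ is a sink of $g$.
\end{proof}

\section{Center curves and tori}\label{sec:curves}

Outside $P\ti\bbT^2$, the line field $\Ec$ is smooth. Its integral curves there are
the sets $\Phi(L\ti\{v\})$, where $L$ is a horizontal leaf in $\Sigma\sans P$ and
$v\in\bbT^2$. We use this to finish the proof of the first theorem.

\begin{proof}[Proof of item (3) of Theorem \ref{thm:four}]
Suppose $\gamma$ is a closed center curve. If $\gamma$ lies in $P\ti\bbT^2$, then
it is a line in the direction $e_-$. This direction is irrational, so the line is
not closed. If $\gamma$ is disjoint from $P\ti\bbT^2$, then it projects to a closed
horizontal leaf.

In the remaining case, there is an open subarc of $\gamma$ which is disjoint from
$P\ti\bbT^2$ and has both endpoints in that set. Its projection to $\Sigma$ moves
monotonically along a horizontal leaf and converges to a point of $P$ at each end.
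It is therefore a horizontal segment joining two singularities. Both of the last
two cases contradict Lemma \ref{lemma:noconn}.
\end{proof}

\begin{proof}[Proof of item (4) of Theorem \ref{thm:four}]
Fix $p\in P$ with $2m\ge4$ prongs and fix $v\in\bbT^2$. For $j=0,\ldots,2m-1$ and
small $r>0$, define
\[
 c_j(r)=\Phi\bigl((r,j\pi),v\bigr)=\bigl((r,j\pi),\ v+(-1)^jr^\alpha e_-\bigr).
\]
These are pairwise disjoint center curves. They have finite length and converge to
$(p,v)$ as $r\to0$.

Suppose there is a foliation tangent to $\Ec$. Since $\Ec$ is uniquely integrable
along $c_j$, each $c_j$ lies in a single leaf. Leaves of a foliation of a closed
manifold are complete, so $c_j$ converges to $(p,v)$ within that leaf. The leaf
through $(p,v)$ then contains at least four disjoint arcs converging to one point.
This is impossible in a 1-manifold.
\end{proof}

The next result shows that the tori are forced in any skew product of this type.

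\begin{prop}\label{prop:forced}
Let $\Sigma$ be a closed surface of non-zero Euler characteristic, and suppose
\[
 f(z,v)=(g(z),\ Av+w(z))
\]
is a partially hyperbolic diffeomorphism of $\Sigma\ti\bbT^2$ with $A$ hyperbolic
and $\dim\Ec=1$. Then some periodic fiber is an attracting $cu$-torus or a
repelling $cs$-torus.
\end{prop}
\begin{proof}
The inverse of $f$ has the same form, so assume $\dim\Es=2$. If $\xi\notin\Ecu$ and
$0\ne\xi'\in\Ecu$ are vectors at the same point, then
\[
 \|Df^{-k}\xi\|\to\infty
 \quad\text{and}\quad
 \|Df^{-k}\xi\|/\|Df^{-k}\xi'\|\to\infty
\]
as $k\to\infty$. The first limit shows that the unstable eigenvector $e_+$ of $A$
lies in $\Ecu$ at every point. The second shows that $\Ecu(z,v)$ does not depend on
$v$. Indeed, $Df^{-k}(z,v)$ does not depend on $v$, and if the planes $\Ecu(z,v)$
and $\Ecu(z,v')$ were distinct, each would contain a vector outside the other. Each
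of these two vectors would then outgrow the other.

Let $S$ be the set of $z$ for which $\Ecu(z,v)$ is tangent to the fiber. It is
compact and $g$-invariant. Outside $S$, the plane $\Ecu$ meets the tangent space of
the fiber in $\bbR e_+$ and so projects to a continuous line field. As $\Sigma$ has
no line field, $S$ is non-empty. Over $S$, the projection $\Es\to T\Sigma$ is an
isomorphism. Thus an iterate of $g$ is a local contraction near $S$, and so $S$ is
a finite union of periodic sinks. The fibers over $S$ are the required tori.
\end{proof}

\section{Hyperbolic leaves}\label{sec:leaves}

This section proves Theorem \ref{thm:sphere}. The letters $A$, $M$, and $f$ now
denote new objects.

Let $C$ be the companion matrix of $q(x)=x^3-3x+1$. The values of $q$ at
$-2,0,1,2$ show that its roots satisfy
\[
 \theta_1\in(1,2),\qquad\theta_2\in(0,1),\qquad\theta_3\in(-2,0).
\]
Since $q(0)=1$ and $q(1)=-1$, both $C$ and $C-I$ are invertible over $\bbZ$. Fix
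$n\ge1$ and define commuting matrices $A,B\in SL(3n,\bbZ)$ as the direct sums of
$n$ copies of $(C-I)^2$ and of $C^2$, respectively. There is a decomposition
\[
 \bbR^{3n}=V_1\oplus V_2\oplus V_3,\qquad\dim V_j=n,
\]
such that $A$ acts on $V_j$ as the scalar $a_j=(\theta_j-1)^2$ and $B$ acts as the
scalar $b_j=\theta_j^2$. Fix a Euclidean norm on each $V_j$, and set
\[
 \kappa_j=\frac{\log b_j}{\log b_1}
 \quad\text{and}\quad
 \sigma_j=\log a_j-\kappa_j\log a_1 .
\]

\begin{lemma}\label{lemma:sigma}
We have $\sigma_2<0<\sigma_3$.
\end{lemma}
\begin{proof}
Since $b_2<1<b_1$, the number $\kappa_2$ is negative. Since $a_1$ and $a_2$ are
both less than one, it follows that $\sigma_2<0$. The identities
$a_1a_2a_3=b_1b_2b_3=1$ give $\sigma_1+\sigma_2+\sigma_3=0$, and $\sigma_1=0$ by
definition.
\end{proof}

Write points of $\bbR^{3n}\ti(0,\infty)$ as $(v,y)$ with $v=v_1+v_2+v_3$. Let
$\Gamma$ be the group generated by the translations of $v$ by $\bbZ^{3n}$ and by
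the map
\[
 \hat B(v,y)=(Bv,\ b_1y).
\]
As $b_1>1$, the quotient $F$ of $\bbR^{3n}\ti(0,\infty)$ by $\Gamma$ is a
$\bbT^{3n}$-bundle over the circle. Its fundamental group is
$\bbZ^{3n}\rtimes\bbZ$. The map
\[
 \hat A(v,y)=(Av,\ a_1y)
\]
commutes with $\hat B$ and normalizes $\Gamma$.

Regard $\bbH=V_1\ti(0,\infty)$, with the metric $(|dv_1|^2+dy^2)/y^2$, as hyperbolic
space of dimension $n+1$. Then
\[
 \bbR^{3n}\ti(0,\infty)=\bbH\ti V_2\ti V_3 .
\]
The map $\hat A$ and all elements of $\Gamma$ respect this product. They act on
$\bbH$ by horizontal translations and dilations, which are isometries. Taking
derivatives in the first factor, they therefore act on
\[
 \tilde M=T^1\bbH\ti V_2\ti V_3 .
\]
Define $M=\tilde M/\Gamma$. This is the unit tangent bundle of a foliation of $F$
by hyperbolic leaves.

\begin{lemma}\label{lemma:product}
The manifold $M$ is analytically diffeomorphic to $S^n\ti F$.
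\end{lemma}
\begin{proof}
The Euclidean direction of a tangent vector gives an identification
$T^1\bbH=S^n\ti\bbH$. Translations and dilations act trivially on the factor $S^n$.
\end{proof}

Let $\gamma_t$ be the flow on $\tilde M$ which is the geodesic flow on $T^1\bbH$ and
the identity on $V_2\ti V_3$. It commutes with $\Gamma$ and with $\hat A$. Both
$\gamma_t$ and $\hat A$ descend to $M$, where we keep the same names for them. By
Lemma \ref{lemma:sigma}, there is $\tau>0$ such that
\begin{equation}\label{eq:tau}
 \sigma_2+\tau|\kappa_2|<0<\sigma_3-\tau|\kappa_3| .
\end{equation}
Define
\[
 f=\hat A\circ\gamma_\tau .
\]

Recall that the geodesic flow on $T^1\bbH$ has an invariant splitting
$G^s\oplus G^c\oplus G^u$, with $G^c$ the direction of the flow. The splitting is
orthogonal for the Sasaki metric, and the time $t$ map multiplies norms on the three
bundles by exactly $e^{-t}$, $1$, and $e^t$. These bundles, along with
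$G^s\oplus G^c$ and $G^c\oplus G^u$, are tangent to real analytic foliations which
are preserved by all isometries of $\bbH$. Set
\[
 \Es=G^s\oplus V_2,\qquad\Ec=G^c,\qquad\Eu=G^u\oplus V_3 .
\]
These bundles are invariant under $\Gamma$, $\hat A$, and $\gamma_t$, and so they
define an $f$-invariant splitting of $TM$.

\begin{prop}\label{prop:absolute}
There are a metric on $M$ and a constant $\nu<1$ such that $Df$ is an isometry on
$\Ec$, and $\|Df|_{\Es}\|\le\nu$ and $\|Df^{-1}|_{\Eu}\|\le\nu$ at every point.
\end{prop}
\begin{proof}
Give $\tilde M$ the sum of the Sasaki metric on $T^1\bbH$ and
\[
 y^{-2\kappa_2}|dv_2|^2+y^{-2\kappa_3}|dv_3|^2 ,
\]
where $y$ is the height of the base point in $\bbH$. Since $b_j=b_1^{\kappa_j}$,
this metric is $\Gamma$-invariant. The five bundles $G^s$, $G^c$, $G^u$, $V_2$,
$V_3$ are orthogonal and invariant, so we may treat them separately.

The map $\hat A$ is an isometry on the first three. Hence $Df$ multiplies their
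norms by $e^{-\tau}$, $1$, and $e^\tau$. For $j=2,3$, the map $\hat A$ multiplies
the norm on $V_j$ by $a_ja_1^{-\kappa_j}=e^{\sigma_j}$. Along a unit speed geodesic
of $\bbH$, the derivative of $\log y$ is at most one in absolute value. Therefore
$\gamma_\tau$ multiplies the norm on $V_j$ by a factor between
$e^{-\tau|\kappa_j|}$ and $e^{\tau|\kappa_j|}$. By \eqref{eq:tau}, $Df$ uniformly
contracts $V_2$ and uniformly expands $V_3$.
\end{proof}

Let $s:M\to[-1,1]$ be the vertical coordinate on the factor $S^n$ given by Lemma
\ref{lemma:product}. The sets $\{s=1\}$ and $\{s=-1\}$ are the copies of $F$ over
the two poles.

\begin{lemma}\label{lemma:lyap}
The function $s$ is invariant under $\hat A$, and $\dot s=-(1-s^2)$ along the flow
$\gamma_t$.
\end{lemma}
\begin{proof}
The first claim holds since $\hat A$ acts on $\bbH$ by a dilation. Along a unit
speed geodesic, $s=\dot y/y$. On a vertical geodesic, this is constantly $\pm1$. On
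any other geodesic, $y=c/\cosh(t-t_0)$ for constants $c$ and $t_0$, and so
$s=-\tanh(t-t_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Item (1) is Proposition \ref{prop:absolute}. For item (2), take the five foliations
of $T^1\bbH$ described above, and multiply their leaves by $V_2$ in the stable and
center-stable cases and by $V_3$ in the unstable and center-unstable cases. The
resulting analytic foliations of $\tilde M$ are invariant under $\Gamma$ and $f$.

The center leaves are the orbits of $\gamma_t$, which commutes with $f$. By Lemma
\ref{lemma:lyap}, $s\circ f^k=s\circ\gamma_{k\tau}$ for all $k\in\bbZ$. Thus, for
both $f$ and the flow, $\{s=-1\}$ is an attractor, $\{s=1\}$ is a repeller, and
every other orbit goes from the repeller to the attractor. This is item (3).

Finally, lift $s$ to a finite cover of $M$. It is strictly monotone along each
center leaf in the non-empty open set $\{|s|<1\}$. If a continuous flow has the
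center leaves as its orbits, then no point of this set is recurrent for that flow.
By Poincar\'e recurrence, such a flow cannot preserve a finite measure of full
support. This property is invariant under homeomorphisms, and item (4) follows.
\end{proof}

\begin{remark}
On the mapping torus of $\hat A:M\to M$, the flow $\gamma_t$ and the suspension flow
commute and define a locally free action of $\bbR^2$. The element $(\tau,1)$ acts on
each copy of $M$ as $f$. By Proposition \ref{prop:absolute}, this is an Anosov
action with a real analytic splitting. It has no dense orbit, since the sign of
each horizontal coordinate on $S^n$ is preserved. The manifold has polycyclic
fundamental group, and for $n\ge2$ it is not aspherical.
\end{remark}

\appendix
\section{Bounds on cocycles}

This appendix proves the two lemmas used in section \ref{sec:switch}. Both are
well known, and the first is essentially the one given in \cite[Section 2]{Ham16}.
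Let $f$ be a homeomorphism of a compact metric space $M$.

\begin{lemma}\label{lemma:subadd}
Let $\beta_k:M\to\bbR$, for $k\ge1$, be continuous functions with
$\beta_{j+k}\le\beta_j+\beta_k\circ f^j$. If some $\beta_\ell$ is negative on the
non-wandering set, then $\beta_k\to-\infty$ uniformly on $M$.
\end{lemma}
\begin{proof}
Choose $\delta>0$ so that the open set $W=\{\beta_\ell<-\delta\}$ contains the
non-wandering set. Cover $M\sans W$ by finitely many open sets, say $K$ of them,
each disjoint from all of its positive iterates. An orbit visits each of these sets
at most once, and so it spends at most $K$ iterates outside $W$. Let $C$ be a bound
for $|\beta_1|,\ldots,|\beta_\ell|$. If $k=j\ell+i$ with $0\le i<\ell$, then
subadditivity gives
\[
 \beta_k\le-\delta j+K(C+\delta)+C.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma:complement}
Let $T$ be an automorphism, covering $f$, of a continuous normed vector bundle $E$
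over $M$, and let $L\subset E$ be a continuous invariant line bundle. If there is
$k\ge1$ such that $\|T^k|_{E/L}\|<\|T^k|_L\|$ at every point, then $L$ has a
continuous invariant complement.
\end{lemma}
\begin{proof}
Continuous complements of $L$ correspond to continuous bundle maps $\pi:E\to L$
which are the identity on $L$. These maps form a complete affine space modelled on
the continuous sections of $\operatorname{Hom}(E/L,L)$ with the supremum norm. The
operator $\mathcal{T}\pi=(T|_L)^{-1}\circ\pi\circ T$ preserves this space. By the
hypothesis and compactness, $\mathcal{T}^k$ is a contraction. Its unique fixed
point $\pi$ is also fixed by $\mathcal{T}$, and $\ker\pi$ is the desired
complement.
\end{proof}

\end{document}
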